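# The limits of relaxing symmetry in equilibrium seeking: min-max optimization with one or two maximizing variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Equilibrium seeking in nonmonotone games is tractable when interactions are symmetric, because the game then has a potential. We determine what happens when $k$ scalar agents maximize the potential while $n$ agents minimize it. For $k=1$ we find an $\varepsilon$-stationary point in time $\mathrm{poly}(n,1/\varepsilon)$, without any convexity or concavity. For exponentially small $\varepsilon$, the same problem is PPAD-complete in seven dimensions. For $k=2$ it is PPAD-complete already at inverse-polynomial accuracy and needs $(1/\varepsilon)^{\Omega(n)}$ queries, which matches grid search up to the constant in the exponent. The same lower bound holds for Nash equilibria of convex games in which a single pair of agents interacts asymmetrically.

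## 1. Introduction

Fabiani, Simonetto and Goulart [1] let a coordinator steer the agents of a nonmonotone game to equilibrium through personalized incentives. Their scheme assumes that the Jacobian of the pseudo-gradient is symmetric, and they close by proposing to relax this assumption. We study two minimal relaxations. In one, a single entry of the Jacobian is changed by a constant. In the other, $k$ scalar agents maximize the potential and the rest minimize it. The latter is nonconvex–nonconcave min-max optimization.

For a smooth $f$ on a product $X\times Y$ of compact convex sets, put

$$\operatorname{gap}(x,y)=\max_{x'\in X}\langle\nabla_xf,\,x-x'\rangle+\max_{y'\in Y}\langle\nabla_yf,\,y'-y\rangle .$$

A point is *$\varepsilon$-stationary* if its gap is at most $\varepsilon$. Brouwer's theorem gives a point of gap zero. Let $\mathrm{MM}(n,k,\varepsilon)$ be the problem of finding an $\varepsilon$-stationary point when $X=[0,1]^n$, $Y=[0,1]^k$, $|\nabla f|\le1$ and $\nabla f$ is 1-Lipschitz.

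A query returns $f$ and $\nabla f$ at one point. In statements about PPAD, a polynomial-time machine evaluates them to any requested precision, and the Lipschitz bounds are a promise. The problem belongs to PPAD [2].

### Previous results

- For $k=0$, gradient descent takes time $\mathrm{poly}(n,1/\varepsilon)$. With $\varepsilon$ given in binary, the problem is CLS-complete [8]. Algorithms polynomial in $n$ and $1/\varepsilon$ also exist when $f$ is concave in $y$ [9].
- Daskalakis, Skoulakis and Zampetakis [2] proved hardness when the constraints couple $x$ and $y$. Bernasconi and Castiglioni [3] proved PPAD-hardness on the hypercube. This was extended to quadratic objectives and team zero-sum games in [5, 6].
- Bernasconi, Castiglioni, Celli and Hollender [4] proved a query lower bound of $2^{n^{\Omega(1)}}$ for $k=n$.
- In fixed dimension, the best known result is CLS-hardness. Kalavasis, Patsilinakos, Skoulakis and Zampetakis [7] proved it for $n=k=1$.

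All the constructions in [3–6] use polynomially many maximizing variables.

### New results

Below, $c,C,n_0$ are positive absolute constants. Query lower bounds hold for randomized algorithms that succeed with probability $2/3$.

**Theorem 1 (two maximizing variables).** $\mathrm{MM}(n,2,n^{-C})$ is PPAD-complete. For all $n\ge n_0$ and $\varepsilon\le n^{-C}$, solving $\mathrm{MM}(n,2,\varepsilon)$ requires $(1/\varepsilon)^{cn}$ queries.

Grid search uses $(n/\varepsilon)^{O(n)}$ queries when $k\le n$. In this range of $\varepsilon$, the query complexity is therefore $(1/\varepsilon)^{\Theta(n)}$ for every $2\le k\le n$.

**Theorem 2 (one maximizing variable).**

(a) Let $X$ be compact and convex with diameter at most $D$, where $D\ge1$. Let $Y=[0,1]$ and $\varepsilon\le 1/2$. Under the same bounds on $\nabla f$, a deterministic algorithm finds an $\varepsilon$-stationary point with $O(D^6\varepsilon^{-4}\log^2(1/\varepsilon))$ gradient queries and projections. It solves $\mathrm{MM}(n,1,\varepsilon)$ in time $\mathrm{poly}(n,1/\varepsilon)$.

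(b) $\mathrm{MM}(6,1,\varepsilon)$ is PPAD-complete when $\varepsilon$ is given in binary.

This classifies the problem for every fixed $k$:

| | $\varepsilon=1/\mathrm{poly}(n)$ | $\varepsilon$ in binary |
|---|---|---|
| $k=0$ | polynomial time | CLS-complete [8] |
| $k=1$ | **polynomial time** | **PPAD-complete** |
| $k\ge2$ | **PPAD-complete** | **PPAD-complete** |

The next two results concern Nash equilibria in the usual sense.

**Theorem 3 (one asymmetric pair).** Consider games with $n$ agents, strategies $x_i\in[-1,1]$, and costs

$$g_1=\Psi(x)+\kappa x_1x_2,\qquad g_i=\Psi(x)\quad(i\ge2).$$

Here $\kappa\in(0,1]$ is known, $\Psi$ and $\nabla\Psi$ are 1-Lipschitz, and $\Psi$ is strongly convex in each single variable. Finding a pure $\varepsilon$-Nash equilibrium is PPAD-hard for $\varepsilon=n^{-C}$. For all $n\ge n_0$ and $\varepsilon\le n^{-C}$, it requires $(1/\varepsilon)^{cn}$ queries to $(\Psi,\nabla\Psi)$.

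This applies to the protocol of [1]. There the coordinator adds costs $\frac\mu2(x_i-a_i)^2$, with $\mu$ at least twice the Lipschitz constant of the pseudo-gradient $G$, and observes the resulting equilibrium and costs. That equilibrium is the fixed point of the $\frac12$-contraction $x\mapsto\Pi(a-G(x)/\mu)$, so $b$ bits of it cost $O(b+\log n)$ queries. Hence a coordinator that works with $\mathrm{poly}(n,\log\frac1\varepsilon)$-bit observations needs $(1/\varepsilon)^{\Omega(n)}$ rounds, whatever its learning rule.

**Corollary 4 (finite games).** Consider zero-sum games between a team of $n$ players with two actions each and a team of two players with four actions each. Payoffs lie in $[-1,1]$ and are given by a circuit or an oracle. Finding a mixed $n^{-C}$-Nash equilibrium is PPAD-hard and requires $2^{n^{\Omega(1)}}$ payoff queries.

Against a single adversary there is a fully polynomial approximation scheme, given access to expected payoffs [10].

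### Method and credit

The main device is a *motor*: a periodic family of min-max problems whose value increases with the phase at every stationary point that can be found efficiently. A motor supplies a non-conservative force without any maximizing variables beyond its own. We show that one such force, acting on one coordinate of a potential game, is enough for hardness.

Hiding unwanted solutions behind a second hard instance is an idea from [8] and [3]. Our tubes follow [14, 16], and the clocked computation in Section 5.1 is in the spirit of [18]. Section 7 uses copying and averaging of players, as in [17, 6]. The algorithm adapts the mountain-pass bisection of Barutello and Terracini [11].

## 2. The algorithm: proof of Theorem 2(a)

The algorithm descends in *both* variables and lets $y$ overshoot its interval. A state is a pair $(x,v)\in X\times\mathbb R$. Let $y$ be the projection of $v$ onto $[0,1]$, and put $d=v-y$, $z=(x,y)$ and $g=\partial_yf(z)$. One step is

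$$x^+=\Pi_X\big(x-\nabla_xf(z)\big),\qquad v^+=v+d-g .$$

This map is 3-Lipschitz, because $v\mapsto v+d$ is 2-Lipschitz. Since $|g|\le1$, the sets $\{v\ge2\}$ and $\{v\le-1\}$ are invariant. Call an orbit *absorbed* once it enters one of them.

**Descent.** The projection inequality gives $(y+2d-g-y^+)(y-y^+)\le0$. Also $d(y-y^+)\ge0$. Hence $g(y^+-y)\le-(y^+-y)^2$. Together with the corresponding inequality for $x$ and smoothness, this gives

$$f(z^+)\le f(z)-\tfrac12|z^+-z|^2 .$$

Let $\delta=\varepsilon/(4D)$, and call a step *short* if $|z^+-z|\le\delta$. As $f$ varies by at most $2D$, an orbit has at most $4D/\delta^2$ steps that are not short.

**Short steps.** In a short step, for every $x'\in X$,

$$\langle\nabla_xf,x-x'\rangle\le\langle\nabla_xf,x-x^+\rangle+\langle x-x^+,x^+-x'\rangle\le\delta+D\delta\le\varepsilon/2 .$$

Suppose that $z$ is not $\varepsilon$-stationary. Then either $g<-\varepsilon/2$ and $y>0$, or $g>\varepsilon/2$ and $y<1$. In the first case $d\ge0$, and

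$$d^+=v^+-y^+\ge(y+2d+\varepsilon/2)-(y+\delta)\ge2d+\varepsilon/4 .$$

So $y^+=1$. If the next step is also short and its starting point is not $\varepsilon$-stationary, it falls under the first case again. The second case is symmetric. Thus $j=\lceil\log_2(1+4/\varepsilon)\rceil$ such steps in a row give $|d|\ge1$, which is absorption.

It follows that within

$$T=j\big(\lfloor4D/\delta^2\rfloor+1\big)=O(D^3\varepsilon^{-2}\log(1/\varepsilon))$$

steps, every orbit meets an $\varepsilon$-stationary point or is absorbed.

**Bisection.** Fix $x_0\in X$. The initial values $v=-1$ and $v=2$ are absorbed on opposite sides. Run $T$ steps from the midpoint of the current interval, and stop if an $\varepsilon$-stationary point appears. Otherwise keep the half whose ends are absorbed on opposite sides.

Orbits absorbed on opposite sides are at distance at least 3 at time $T$, so their initial values differ by at least $3^{1-T}$. After $2T$ rounds the interval would have length $3\cdot4^{-T}<3^{1-T}$. The algorithm therefore stops within $2T^2$ steps.

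For the time bound, use the parameters for $\varepsilon/2$ and stop when the computed gap is at most $3\varepsilon/4$. Since the step map is 3-Lipschitz, $O(T+\log n)$ bits keep each computed orbit within $\varepsilon/(100D)$ of the exact one. This suffices both to test the gap and to read off the absorbing side. ∎

## 3. Preliminaries for the lower bounds

### Sperner's problem

Give $\xi\in\mathbb R^2$ a third coordinate $\xi_3=N-\xi_1-\xi_2$. A Sperner instance assigns to each lattice point with $\xi_1,\xi_2,\xi_3\ge0$ a colour $i\in\{1,2,3\}$ such that $\xi_i>0$. Each unit square is cut into two triangles by its antidiagonal. The task is to find a trichromatic triangle.

Fix integers $m\ge1$ and $B\ge2$ with $3\le N\le B^m$. We use three known facts.

- **(S1)** The problem is PPAD-complete when a circuit gives the colours [12].
- **(S2)** Randomized algorithms need $\Omega(\sqrt N)$ colour queries [13].
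- **(S3)** The standard path-following reduction [15] gives maps $S,P:V\to V$ with $P(0)=0\ne S(0)$, where $V=\{0,\dots,B-1\}^\ell$ and $\ell=2m+O(1)$. They are evaluated efficiently with $O(1)$ colour queries. Any $v$ with $P(S(v))\ne v$, or with $S(P(v))\ne v\ne0$, yields a trichromatic triangle.

### Conventions

Put $M=mB$. From now on, "poly" denotes a bound $M^{O(1)}$ that has an absolute exponent and does not depend on the colouring. All boxes have dimension $O(m)$ and coordinates bounded by poly. A function on a box is *tame* if:

- it is $C^2$, and it and its derivatives of order at most two are bounded by poly;
- its value and gradient at a point are determined by $O(1)$ colour queries, and can be computed to $b$ bits in time polynomial in $m$, $\log B$, $b$ and the length of the point.

Sums, products and compositions of boundedly many tame functions are tame. A point *reveals* if a fixed polynomial-time procedure recovers a trichromatic triangle from it with $O(1)$ colour queries.

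We use stationarity in the following form. Let $d$ be a displacement that keeps an $\eta$-stationary point of $f$ in its box. Then

$$\langle\nabla f,d\rangle\ge-\eta\ \text{ if $d$ moves only minimizing variables},\qquad \langle\nabla f,d\rangle\le\eta\ \text{ if $d$ moves only maximizing variables}.\tag{1}$$

Let $\chi(a)=6a^5-15a^4+10a^3$ on $[0,1]$, with $\chi=0$ to the left and $\chi=1$ to the right. This function is $C^2$, and $0\le\chi'\le2$.

**Lemma 5.** There is a $C^2$ map $r:\mathbb R^2\to\mathbb R^2$, efficiently computable with four colour queries, such that:

1. $r(p)=p$ if $|p|_\infty\ge1/2$, and always $|r(p)|_\infty\le\max(1,|p|_\infty)$;
2. its derivatives of order $j=1,2$ are $O(N^j)$;
3. if $|r(p)|_\infty<1/24$, then $p$ reveals.

*Proof.* Colour each lattice point outside the large triangle by the least $i$ with $\xi_i>0$. This creates no new trichromatic triangle. Indeed, on such a triangle each $\xi_i$ is at least 1 at some vertex, hence nonnegative at all three.

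Put $p_3=-p_1-p_2$ and $\xi_i=N/3+8Np_i$. Let $a,b$ be the values of $\chi$ at the fractional parts of $\xi_1,\xi_2$. Give the corners of the unit square containing $\xi$ the weights $(1-a)(1-b)$, $a(1-b)$, $(1-a)b$, $ab$. Let $W_i$ be the total weight of colour $i$. Define

$$\psi=1-\chi(2-4|p_1|)\,\chi(2-4|p_2|),\qquad r_i=(1-\psi)\big(W_i-\tfrac13\big)+\psi p_i ,$$

and $r=(r_1,r_2)$. Properties 1 and 2 are immediate. Since $r_1+r_2+r_3=0$, we have $|r|_\infty\ge1/24$ whenever some $r_i\le-1/12$.

If $|p|_\infty\ge1/4$, some $p_i\le-1/8$. Then $\xi_i\le-2$, so $W_i=0$ and $r_i\le-1/8$.

If $|p|_\infty<1/4$, then $\psi=0$. Suppose the square contains no trichromatic triangle. Then either a colour is missing, or the ends of the antidiagonal share a colour and the other two corners carry the other two colours. In the latter case the weights of those two corners have product at most $1/16$. In both cases some $W_i\le1/4$, so $r_i\le-1/12$.

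Hence $|r(p)|_\infty<1/24$ forces a trichromatic triangle in the square containing $\xi$. It can be found from an approximation of $\xi$ by checking the adjacent squares as well. ∎

## 4. The reduction

Let $Y=[-1,1]^k$. The variable $y\in Y$ is maximized, and every other variable is minimized. We need two ingredients.

**Definition.** A *hidden saddle* consists of a tame $q:Z\times Y\to\mathbb R$, a tame $\zeta:Y\to Z$ and $\eta=1/\mathrm{poly}\le1$ such that:

- $q(\zeta(y),y)\le-2$ for all $y\in Y$;
- every $\eta$-stationary point of $q$ with $q<1$ reveals.

**Definition.** An *outsider instance* consists of tame functions $\theta,s$ on $X\times[-2,2]$, where $X$ is a box centred at 0, and $\eta=1/\mathrm{poly}\le1$. We require that whenever $x$ is $\eta$-stationary for minimizing $\theta(\cdot,t)$, either $(x,t)$ reveals or

$$\big(s(x,t)\ge1\text{ and }t\ge-1\big)\quad\text{or}\quad\big(s(x,t)\le-1\text{ and }t\le1\big).\tag{2}$$

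Think of a team that minimizes $\theta$, and one outsider who controls $t$ with marginal cost $s$. Condition (2) says that the outsider wants to move and has room to do so.

**Lemma 6 (motor).** Given a hidden saddle, there is a function $g(z,y;\phi)$, 4-periodic in $\phi$ and tame on each period, with the following property. If $(z,y)$ is $\eta$-stationary for $g(\cdot,\cdot;\phi)$, then either $(z,y)$ reveals or $\partial_\phi g(z,y;\phi)\ge1$.

*Proof.* Let $L=\mathrm{poly}$ be a Lipschitz constant of $q$, and put

$$\bar q=\tfrac12L^2|z-\zeta(y)|^2-\tfrac32 .$$

Then $q\le-2+L|z-\zeta(y)|\le\bar q$. At an $\eta$-stationary point of $\bar q$, moving $z$ to $\zeta(y)$ in (1) gives $L^2|z-\zeta(y)|^2\le1$. So $\bar q\le-1$ there.

Choose $A=\mathrm{poly}$ with $\bar q-q\le A$, and let $\Lambda=A+4$. Put

$$g_0=g_4=q,\qquad g_1=\Lambda q,\qquad g_2=\Lambda\bar q+1,\qquad g_3=\bar q-A-1 .$$

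For $j\in\{0,1,2,3\}$ and $\sigma\in[0,1]$, define

$$g(\cdot,\cdot;j+\sigma)=(1-\chi(\sigma))\,g_j+\chi(\sigma)\,g_{j+1}+\sigma-\chi(\sigma).$$

The periodic extension is $C^2$, and

$$\partial_\phi g=1+\chi'(\sigma)\,(g_{j+1}-g_j-1).$$

It remains to show that $g_{j+1}-g_j\ge1$ at every $\eta$-stationary point that does not reveal.

- For $j=0$, the function is $\lambda q$ plus a constant, with $\lambda\ge1$. The point is thus $\eta$-stationary for $q$, so $q\ge1$. Hence $g_1-g_0=(\Lambda-1)q\ge1$.
- For $j=1$, we have $g_2-g_1=\Lambda(\bar q-q)+1\ge1$ everywhere.
- For $j=2$, the function is $\lambda\bar q$ plus a constant, with $\lambda\ge1$. So $\bar q\le-1$, and $g_3-g_2=-(\Lambda-1)\bar q-A-2\ge1$.
- For $j=3$, we have $g_4-g_3=q-\bar q+A+1\ge1$ everywhere. ∎

**Proposition 7.** Given a hidden saddle and an outsider instance, there are a tame $f$ on $(X\times[-2,2]\times Z)\times Y$ and $\varepsilon_0=1/\mathrm{poly}$ such that every $\varepsilon_0$-stationary point of $f$ reveals.

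*Proof.* Use the smaller of the two values of $\eta$. Writing $s=s(x,t)$, define

$$f=\theta(x,t)+\kappa\big[\chi(s)\,g(z,y;Ht)+\chi(-s)\,g(z,y;-Ht)\big].$$

The $x$-gradient of the bracket is bounded by poly, independently of $H$. Choose $\kappa=1/\mathrm{poly}\le1$ so that the second term changes the $x$-part of the gap by at most $\eta/2$. Then choose $H=\mathrm{poly}$ with $\kappa H\ge1+\sup|\partial_t\theta|$. Put $\varepsilon_0=\kappa\eta/2$.

Suppose an $\varepsilon_0$-stationary point does not reveal. Then $x$ is $\eta$-stationary for $\theta(\cdot,t)$, so (2) holds.

Suppose first that $s\ge1$ and $t\ge-1$. Then $\chi(s)=1$, $\chi(-s)=0$ and $\chi'(\pm s)=0$. So $(z,y)$ is $\eta$-stationary for $g(\cdot,\cdot;Ht)$, and Lemma 6 gives

$$\partial_tf=\partial_t\theta+\kappa H\,\partial_\phi g\ge1 .$$

Moving $t$ to $t-1$ contradicts (1). In the other case of (2), the same argument gives $\partial_tf\le-1$, and moving $t$ to $t+1$ contradicts (1). ∎

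## 5. Hidden saddles

In this section $\delta=1/100$ and $K=4/\delta^2$.

### 5.1 Two maximizing variables

**Proposition 8.** For all $m$ and $B$ there is a hidden saddle with $k=2$ and $\dim Z=O(m)$.

A clock runs a circuit one gate at a time. The circuit copies $y$, evaluates $r$ near that point, and finally pushes $y$ along the result. Advancing the clock lowers $q$. The map $r$ itself need not be tame, so the circuit first magnifies its argument $m$ times by a factor $B$.

*Proof.* **The gates.** Let $J=m+3$. Use registers

$$z_1\in\mathbb R^2,\qquad z_2,\dots,z_{m+2}\in\mathbb C^2,\qquad z_J\in\mathbb R^2,$$

with all real coordinates in $[-5,5]$. Scalar operations act coordinatewise. Write $e(a)=\exp(2\pi ia)$, and define

$$F_1=y,\qquad F_2=e(z_1),\qquad F_j=\chi(4|z_{j-1}|-1)\Big(\frac{z_{j-1}}{|z_{j-1}|}\Big)^{B}\quad(3\le j\le m+2).$$

The last expression is taken to be zero near the origin. These gates are tame.

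Let $d_j$ be the Euclidean norm of $z_j-F_j$. Let $U$ be the open set where $d_j<1/2$ for $2\le j\le m+2$. By induction, on $U$ both coordinates of each of these $F_j$ have modulus one. On $U$ define the smooth function

$$p^*=z_1+\frac1{2\pi}\sum_{j=2}^{m+2}B^{2-j}\operatorname{Arg}(z_j/F_j).$$

Since $|\operatorname{Arg}(z_j/F_j)|\le\pi d_j/2$, we have

$$|p^*-z_1|_\infty\le\max_{2\le j\le m+2}d_j .\tag{3}$$

Let $p^{(j)}$ be the same expression with the sum stopped at $j$. Induction gives $e(B^{j-2}p^{(j)})=z_j/|z_j|$. In particular,

$$e(B^mp^*)=z_{m+2}/|z_{m+2}| .$$

So $B^mp^*$ agrees locally, up to a constant, with a branch of $\arg(z_{m+2})/2\pi$. The first and second derivatives of $p^*$ are therefore $O(B^{-m})$. By Lemma 5 and $N\le B^m$, those of $r(p^*)$ are $O(1)$. Define the last gate by

$$F_J=r(p^*)\prod_{j=2}^{m+2}\chi(2-32d_j^2)\ \text{ on }U,\qquad F_J=0\ \text{ outside }U .$$

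The product vanishes once some $d_j\ge1/4$, so $F_J$ is tame. It equals $r(p^*)$ when all these $d_j$ are less than $\delta$.

**The function.** Add a clock $\tau\in[0,J+2]$, and let $\chi_j=\chi(\tau-j+1)$. Thus $\chi_j$ rises from 0 to 1 on $[j-1,j]$. Put

$$c_1=z_1-\chi_1y+700\,\chi_{J+1}z_J,\qquad c_j=z_j-\chi_jF_j\quad(2\le j\le J),$$

$$q=K\sum_{j=1}^J|c_j|^2-2-\frac{\tau}{J+2}.$$

The minimizing variables are $\tau,z_1,\dots,z_J$. When they all vanish, $q=-2$ for every $y$. So we take $\zeta\equiv0$.

Let $\eta=10^{-6}/(J+2)$, and consider an $\eta$-stationary point with $q<1$. Then $|c_j|<\delta$ for all $j$.

*Case 1: $\tau\in[j-1,j]$ with $1\le j\le J$.* Every real coordinate of $F_j$ has absolute value at most 2. For $j<J$ this is clear. For $j=J$ it follows from $|z_1|_\infty\le1+\delta$, (3) and Lemma 5. Hence $z_j$ can be moved to $z_j+F_j$ inside the box. Also $\tau$ can be moved to $\tau+1$.

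Differentiate in the direction $\dot\tau=1$, $\dot z_j=\chi_j'F_j$, with all other variables fixed. Then $\dot c_j=0$. Every other $c_i$ also has derivative zero: only $\chi_j$ is changing, and any dependence of $c_i$ on $z_j$ is multiplied by a switch that is still zero. By (1),

$$-\frac1{J+2}=\partial_\tau q+\chi_j'\langle\nabla_{z_j}q,F_j\rangle\ge-3\eta,$$

a contradiction.

In the remaining cases $\tau\ge J$, so $\chi_1=\dots=\chi_J=1$. Therefore

$$|z_J-r(p^*)|<\delta,\qquad|p^*-z_1|_\infty<\delta,\qquad z_1=y-700\,\chi_{J+1}z_J+c_1 .\tag{4}$$

*Case 2: $\tau\in[J,J+1]$.* We claim that $y-z_J/100\in Y$. Suppose that $y_i-z_{J,i}/100>1$. Then $z_{J,i}<0$ and $y_i>0.95$. By (4), $z_{1,i}>0.94$ and $p^*_i>0.93$. So $r(p^*)=p^*$ and $z_{J,i}>0.92$, a contradiction. The lower boundary is symmetric, which proves the claim.

By (1), the claim gives $\langle\nabla_yq,z_J\rangle\ge-100\eta$. In the direction $\dot\tau=1$, $\dot y=700\chi_{J+1}'z_J$, every $c_j$ has derivative zero. Hence

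$$-\frac1{J+2}=\partial_\tau q+700\chi_{J+1}'\langle\nabla_yq,z_J\rangle\ge-140001\,\eta,$$

again a contradiction.

*Case 3: $\tau\ge J+1$.* By (4), $700|z_J|_\infty\le7$. So $|r(p^*)|_\infty\le2\delta<1/24$, and the point reveals. ∎

### 5.2 One maximizing variable

**Proposition 9.** For $m=1$ and $B=N$ there is a hidden saddle with $k=1$ and $\dim Z=4$.

Now poly means $N^{O(1)}$, so $r$ is tame. The construction follows a square root of $r$ across the plane.

*Proof.* Identify $\mathbb R^2$ with $\mathbb C$. The minimizing variables are $p,w\in[-2,2]^2$. Put

$$\hat r=\chi(100|r|-1)\frac r{|r|},\qquad\alpha(p)=2\chi(2p_1-1)+2\chi(2|p_2|-1),$$

with $\hat r=0$ where $r=0$. On the support of $\alpha$ we have $\hat r(p)=p/|p|$, and $p$ is at distance at least $1/2$ from the half-line $(-\infty,0]$. Let $\nu(p)$ be the principal square root of $p/|p|$. Define the tame functions

$$\Gamma=\frac{p_2}8+\alpha(p)\operatorname{Re}\big(w\overline{\nu(p)}\big),\qquad q=K\big(|w^2-\hat r(p)|^2+(y-\Gamma)^2\big)-2-\frac{p_1+2}4 .$$

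**The map $\zeta$.** For $\sigma\in[-1,1]$ take $p=-2+i\sigma$ and $w=i\sqrt{-p/|p|}$, using the principal root. This is a smooth curve with $w^2=\hat r(p)$. Along it, $w=\nu$ for $\sigma>0$ and $w=-\nu$ for $\sigma<0$. So

$$\Gamma=\sigma/8+2\chi(2\sigma-1)-2\chi(-2\sigma-1).$$

This fixed $C^2$ function has derivative at least $1/8$, and its range contains $Y$. Let $\zeta(y)$ be the point of the curve where $\Gamma=y$, computed by bisection. Then $q(\zeta(y),y)=-2$.

**Stationary points.** Suppose that an $\eta$-stationary point with $q<1$ does not reveal. Then $|\hat r|=1$ near $p$, by Lemma 5. Moreover $|w^2-\hat r|<\delta$ and $|y-\Gamma|<\delta$. In particular $|w|<1.01$, so (1) gives $|\nabla_wq|\le2\eta$.

If $\alpha(p)>0$, then $|(w\bar\nu)^2-1|<\delta$, so $|\operatorname{Re}(w\bar\nu)|>0.99$. If $p_1\ge1$, this would give $|\Gamma|\ge1.98-0.25>1+\delta$, which is impossible. So $p_1<1$, and (1) gives $\partial_{p_1}q\ge-\eta$.

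Since $|\hat r|=1$ near $p$, we can write $\partial_{p_1}\hat r=i\Omega\hat r$ with $\Omega$ real and $|\Omega|\le\mathrm{poly}$. Differentiate in the direction

$$\dot p_1=1,\qquad\dot p_2=0,\qquad\dot w=i\Omega w/2,\qquad\dot y=\dot\Gamma .$$

The derivative of $w^2-\hat r$ is $i\Omega(w^2-\hat r)$. Hence both penalty terms have derivative zero, and $\dot q=-1/4$.

If $\alpha(p)=0$, then $\nabla\alpha(p)=0$ and $\dot\Gamma=0$. If $\alpha(p)>0$, then $\dot\nu=i\Omega\nu/2$, so $w\bar\nu$ has derivative zero and

$$\dot\Gamma=\partial_{p_1}\alpha\cdot\operatorname{Re}(w\bar\nu),\qquad0\le\partial_{p_1}\alpha\le8 .$$

In both cases $|\dot\Gamma|\le9$.

If $\dot\Gamma>0$, then $\operatorname{Re}(w\bar\nu)>0$. So $\Gamma\ge-1/4$ and $y-1/2\in Y$, and (1) gives $\partial_yq\ge-2\eta$. If $\dot\Gamma<0$, we likewise get $\partial_yq\le2\eta$. Thus $\dot\Gamma\,\partial_yq\ge-18\eta$ always, and

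$$-\tfrac14=\dot q\ge-(19+2|\Omega|)\,\eta .$$

This is false for a suitable $\eta=1/\mathrm{poly}$. ∎

## 6. Outsider instances

**Proposition 10.** For $m=1$ and $B=N$ there is an outsider instance with $X=[-2,2]$.

*Proof.* With $r=r(x,t)$, put

$$\theta=x\big(\chi(100r_1)-\chi(-100r_1)\big),\qquad s=24r_2,\qquad\eta=\tfrac12 .$$

Suppose that $x$ is $\eta$-stationary and $(x,t)$ does not reveal. If $r_1\ge1/24$, then $\partial_x\theta=1$, so $x\le-3/2$. But then $r_1=x<0$, a contradiction. The case $r_1\le-1/24$ is symmetric.

By Lemma 5, therefore, $|s|\ge1$. Since $r_2=t$ whenever $|t|\ge1$, condition (2) follows. ∎

**Proposition 11.** For all $m$ and $B$ there is an outsider instance with $\dim X=O(m)$.

We deform a function whose only critical point lies inside a ball into a function whose critical points all reveal. No critical point crosses the boundary sphere during the deformation. The outsider only looks at which side of the sphere the team is on.

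*Proof.* **Tubes.** Take $S,P,V,\ell$ from (S3). Put

$$E_0=\{(v,S(v)):v\in V\},\qquad E_1=\{(P(v),v):v\in V,\ v\ne0\}.$$

By (S3), every pair in the symmetric difference $E_0\triangle E_1$ yields a trichromatic triangle.

Let $R=2\ell B+6$ and $X=[-2R,2R]^{2\ell+1}$. Write $x=(u,w)$ with $w\in\mathbb R^{2\ell}$. For $e=(v,v')\in V^2$ define

$$\gamma_e(u)=\big((1-\chi(u+2))\,v,\ \chi(u+4)\,v'\big),$$

$$a_e(u)=(1-\chi(u+3))\,\mathbf 1[e\in E_0]+\chi(u+3)\,\mathbf 1[e\in E_1].$$

The curve $\gamma_e$ runs from $(v,0)$ through $(v,v')$ to $(0,v')$, and $|\gamma_e'|\le2R$. Put

$$\beta(w)=\max(0,1-16|w|^2)^3,\qquad h(u)=2u+5R .$$

Then $h\ge R$ on $X$. Let $h_0$ be the $C^2$ function with

- $h_0=h$ for $u\le-1$;
- $h_0'(u)=2-2\chi\big(\frac{u+1}2\big)$ for $|u|\le1$;
- $h_0(u)=h_0(1)\,(1-\chi(u-1))$ for $u\ge1$.

Define

$$\Theta_1=u-h(u)\sum_ea_e(u)\,\beta(w-\gamma_e(u)),$$

$$\Theta_0=u-h(u)\sum_{v\ne0}\beta(w-\gamma_{(v,v)}(u))-h_0(u)\,\beta(w).$$

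At each $u$, the centres $\gamma_e(u)$ with $a_e(u)>0$ are at mutual distance at least 1. For $u\le-3$ their first blocks are distinct lattice points. For $u\ge-2$ their second blocks are. In between, $\gamma_e(u)=e$. The centres in $\Theta_0$ are separated in the same way.

Since $\beta$ is supported in the ball of radius $1/4$, at most one tube contributes to the value and gradient at any point. That tube is found by rounding $w$ and evaluating $S$ and $P$. So both functions are tame.

The two functions agree when $|u|\ge4$ or $|w|\ge2\ell B$. Hence

$$\Theta_0=\Theta_1\quad\text{on }\{|x|>R-2\}.\tag{5}$$

**Gradients.** Outside all tubes the gradient has norm 1. Call a tube *regular* if the function there is $u-h(u)\beta(w-\gamma(u))$. In a regular tube, the derivative in the direction $(1,\gamma'(u))$ is $1-2\beta$. Put $\rho=|w-\gamma(u)|$.

- If $\rho\ge1/8$, then $1-2\beta\ge5/32$.
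- If $\rho\le1/16$, then $1-2\beta\le-1/2$.
- Otherwise, the $w$-gradient has norm $96h\rho(1-16\rho^2)^2\ge3$.

As $|(1,\gamma')|\le3R$, the gradient has norm at least $1/(20R)$ in every regular tube. The tubes of pairs in $E_0\cap E_1$ are regular. Therefore

$$|\nabla\Theta_1(x)|<1/(20R)\ \Longrightarrow\ x\text{ reveals}.\tag{6}$$

For $\Theta_0$, only the tube around $w=0$ with $u\ge-1$ remains. If $u\ge1$, then $\partial_u\Theta_0=1-h_0'\beta\ge1$. If $|u|\le1$ and $|w|\ge1/8$, then $\partial_u\Theta_0\ge5/32$.

On $Q=\{|u|\le1,\ |w|\le1/8\}$ we have

$$1-h_0'(u)=\frac{15u-10u^3+3u^5}8,\qquad0\le h_0'\le2,\qquad1-\beta\le48|w|^2,\qquad h_0\ge2 .$$

These give, for $x\in Q$,

$$\begin{aligned}\langle\nabla\Theta_0(x),x\rangle&=u(1-h_0')+uh_0'(1-\beta)+96h_0|w|^2(1-16|w|^2)^2\\&\ge u^2-96|w|^2+108|w|^2\ \ge\ |x|^2 .\end{aligned}\tag{7}$$

Altogether,

$$|\nabla\Theta_0(x)|\ge\min\big(|x|,\,1/(20R)\big)\quad\text{on }X.\tag{8}$$

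**The instance.** Let $\lambda_0=1/(16R^2)$, so that $\lambda_0X\subset Q$. Put $\lambda(t)=\lambda_0+(1-\lambda_0)\chi(t+1)$, and

$$\theta(x,t)=(1-\chi(t))\,\Theta_0(\lambda(t)x)+\chi(t)\,\Theta_1(x),\qquad s=|x|^2-R^2,\qquad\eta=\lambda_0^2/2 .$$

Let $x$ be $\eta$-stationary for $\theta(\cdot,t)$. If $|x|\le R+1$, the unit ball around $x$ lies in $X$, so $|\nabla_x\theta|\le\eta$. Condition (2) can fail in three ways.

- Suppose $|s|<1$. Then $R-1<|x|<R+1$. Near $x$ we have $\theta(\cdot,t)=\Theta_0(\lambda(t)\,\cdot)$. This is clear for $t\le0$, and for $t\ge0$ it follows from $\lambda(t)=1$ and (5). By (8), $|\nabla_x\theta|\ge\lambda_0^2>\eta$, which is impossible.
- Suppose $s\ge1$ and $t<-1$. Then $\theta=\Theta_0(\lambda_0x)$. By (7), the gap is at least $\langle\nabla_x\theta,x\rangle\ge\lambda_0^2|x|^2>\eta$, which is impossible.
- Suppose $s\le-1$ and $t>1$. Then $\theta=\Theta_1$, and $x$ reveals by (6). ∎

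## 7. Proofs of the hardness results

The gap is unchanged by affine rescaling of coordinates, and it scales linearly with $f$. So we can move a tame function to the unit cube and divide it by poly to meet the normalization of $\mathrm{MM}$. This costs a factor poly in accuracy.

### Proof of Theorem 1

Combine Propositions 7, 8 and 11. For absolute constants $C_1,C_2\ge1$, we obtain a normalized instance with two maximizing variables and at most $C_1m$ minimizing variables. Every $M^{-C_2}$-stationary point of it reveals. Unused variables may be added freely.

For PPAD-hardness, take $B=2$ and $m=\lceil\log_2N\rceil$, and apply (S1). Membership is from [2].

For the query bound, let $n$ be large and $\varepsilon\le n^{-2C_2}$. Take

$$m=\lfloor n/C_1\rfloor,\qquad B=\lfloor\varepsilon^{-1/(2C_2)}\rfloor\ge n,\qquad N=B^m .$$

Then $M\le B^2$, so $\varepsilon\le M^{-C_2}$. Each query, and the final decoding, costs $O(1)$ colour queries. By (S2), the algorithm makes $\Omega(B^{m/2})=(1/\varepsilon)^{\Omega(n)}$ queries. ∎

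### Proof of Theorem 2(b)

Take $m=1$ and $B=N$, and combine Propositions 7, 9 and 10. There are $1+1+4=6$ minimizing variables and one maximizing variable. The accuracy is $N^{-O(1)}$, which has $O(\log N)$ bits. Apply (S1) and [2]. ∎

### Proof of Theorem 3

For a vector field $G$ on a box, define its gap at $\xi$ as $\max_{\xi'}\langle G(\xi),\xi-\xi'\rangle$.

**One asymmetric entry.** Take the outsider instance of Proposition 11. Choose $H,A=\mathrm{poly}$ with $H\ge2+\sup|\partial_t\theta|$ and $A\ge H\sup|s|$. For $\xi=(x,t,\sigma)$ in $\Xi=X\times[-2,2]\times[-A,A]$, put

$$\Phi=\theta+\tfrac12(\sigma-Hs)^2,\qquad G=\nabla\Phi+\sigma e_t ,$$

where $e_t$ is the unit vector of the $t$-coordinate.

Suppose the gap of $G$ at $\xi$ is at most $\varepsilon_1$. Moving $\sigma$ to $Hs$ gives $(\sigma-Hs)^2\le\varepsilon_1$. So, up to errors $\mathrm{poly}\cdot\sqrt{\varepsilon_1}$, we have $G_x=\nabla_x\theta$ and $G_t=\partial_t\theta+Hs$.

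For a suitable $\varepsilon_1=1/\mathrm{poly}$, it follows that $x$ is $\eta$-stationary for $\theta(\cdot,t)$. It also follows that $G_t\ge1$ if $s\ge1$, and $G_t\le-1$ if $s\le-1$. Either alternative in (2) would make the gap at least 1. So $\xi$ reveals.

**Convex costs.** Take two copies $a,b\in\Xi$, with one agent for each coordinate. Put $\xi=(a+b)/2$ and

$$\Psi=\Phi(\xi)+K|a-b|^2 .$$

Every agent has cost $\Psi$, except that the owner of $a_t$ has cost $\Psi+a_ta_\sigma$. For large $K=\mathrm{poly}$, $\Psi$ is strongly convex in each single variable. The two blocks of the pseudo-gradient are

$$\tfrac12\nabla\Phi(\xi)+2K(a-b)+a_\sigma e_t\qquad\text{and}\qquad\tfrac12\nabla\Phi(\xi)-2K(a-b).$$

Suppose that its gap is at most $\varepsilon_1/2\le1$. The deviation $(a,b)\to(b,a)$ gives $4K|a-b|^2\le1+4A$. The deviation $(a,b)\to(\xi',\xi')$ gives

$$\langle\nabla\Phi(\xi),\xi-\xi'\rangle+2K|a-b|^2+a_\sigma(a_t-t')\le\varepsilon_1/2 .$$

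So the gap of $G$ at $\xi$ is at most $\varepsilon_1/2+\mathrm{poly}\cdot|a-b|$, where this poly does not depend on $K$. For large $K=\mathrm{poly}$ the bound is at most $\varepsilon_1$, and the point reveals.

Finally, an $\varepsilon$-Nash equilibrium has gap at most $\mathrm{poly}\cdot\sqrt\varepsilon$. To see this, let each agent move a fraction $\sqrt\varepsilon$ of the way towards its best linearized deviation, and apply Taylor's theorem.

All intervals are centred at 0. Rescaling them to $[-1,1]$ and dividing the costs by poly therefore gives the stated form, with $O(m)$ agents. Extra agents can be added through separate quadratic terms in $\Psi$. Now choose $m$ and $B$ as in the proof of Theorem 1. ∎

### Proof of Corollary 4

Take the function $f$ from the proof of Theorem 1, with $B=2$. Rescale its minimizing variables to $x\in[0,1]^d$, and keep $Y=[-1,1]^2$.

In Proposition 8, $y$ enters only through $|c_1|^2$, and $\zeta\equiv0$. The motor and $f$ combine $q$ and $\bar q$ with nonnegative coefficients. Hence

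$$f=a(x)|y|^2+\langle b(x),y\rangle+c(x),\qquad a\ge0,$$

with tame $a,b,c$. After adding a small multiple of $|y|^2$ and halving $\varepsilon_0$, we may assume that $a\ge1/\mathrm{poly}$. With $\bar y=(y+y')/2$, put

$$\hat f(x,y,y')=f(x,\bar y)-\tfrac14a(x)|y-y'|^2=a\langle y,y'\rangle+\langle b,\bar y\rangle+c .$$

This function is affine in $y$ and affine in $y'$.

In the finite game, each of the two maximizers chooses a corner of $Y$. For each $i\le d$ there are $K$ minimizers with actions $\{0,1\}$, and $\hat x_i$ is the average of their actions. The payoff is $\hat f$ evaluated at $\hat x$ and the two corners.

Consider a mixed $\varepsilon$-Nash equilibrium, and let $x,y,y'$ be the means. By independence, $\mathbb E|\hat x-x|\le\sqrt{d/K}$. So for a player in group $i$, the expected cost of action 1 minus that of action 0 is

$$K^{-1}\big(\partial_{x_i}\hat f(x,y,y')\pm\mathrm{poly}/\sqrt K\big).$$

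Summing the equilibrium inequalities over all players shows that $(x,y,y')$ is $\varepsilon'$-stationary for $\hat f$, where

$$\varepsilon'=(dK+2)\varepsilon+\mathrm{poly}/\sqrt K .$$

The deviation that swaps $y$ and $y'$ gives $a(x)|y-y'|^2\le\varepsilon'$. Therefore $|\nabla_x\hat f-\nabla_xf(x,\bar y)|\le\mathrm{poly}\cdot\varepsilon'$. Moving both $y$ and $y'$ to the same point $y''$ gives

$$\langle\nabla_yf(x,\bar y),y''-\bar y\rangle+\tfrac12a(x)|y-y'|^2\le\varepsilon' .$$

So $(x,\bar y)$ has gap at most $\mathrm{poly}\cdot\varepsilon'$ for $f$, where this poly does not depend on $K$. Choose first $K=\mathrm{poly}$ and then $\varepsilon=1/\mathrm{poly}$ so that this point reveals.

Normalizing and rounding the payoffs changes $\varepsilon$ by a factor poly. The game has $\mathrm{poly}(m)$ players, so (S1) and (S2) complete the proof. ∎

## 8. What remains open

We have not optimized the constant $c$ in Theorem 1, and we do not know whether the exponent 4 in Theorem 2(a) is optimal. For $n=k=1$, the complexity still lies between CLS [7] and PPAD. Our hard objectives are general smooth functions, whereas those of [5, 6] are quadratic polynomials. It is open whether Theorem 1 holds in its PPAD form for polynomials of bounded degree.
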